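\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\ve}{\varepsilon}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}

\title[Steady state large deviations for the KMP model]
{Steady state large deviations for the Kipnis--Marchioro--Presutti
model and for one-dimensional averaging processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Kipnis--Marchioro--Presutti model of heat conduction on an
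interval, coupled to reservoirs at two different temperatures. We prove
that the stationary energy profile satisfies a large deviations
principle, whose rate function is the non-local and non-convex
functional predicted by Bertini, Gabrielli and Lebowitz in 2005. This
is deduced from a theorem on order-preserving random averaging
processes, whose invariant measures are in general unknown. Their
stationary profile $F$ has rate function $-\kappa\int\log F'$, with an
explicit $\kappa$, if and only if an update never copies a value to a
neighboring site. The proof uses neither a formula for the steady state
nor dynamical large deviations.
\end{abstract}

\maketitle

\section{Introduction}

The steady state of a diffusive system driven by two reservoirs is not
a Gibbs measure, and its free energy has to be defined as the large
deviations functional of the density. The macroscopic fluctuation
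theory \cite{BDGJL02, BDGJL15} predicts this functional from the
transport coefficients. There are two classical models for which the
prediction is both non-local and explicit.

The first one is the symmetric exclusion process on an interval. Its
free energy was obtained from a product of matrices by Derrida,
Lebowitz and Speer \cite{DLS}, and from the dynamical large deviations
in \cite{BDGJL03, BG}. Both derivations extend to weak contacts with
the reservoirs, the first in \cite{DHS} and the second in the article
of Bouley, Erignoux and Landim \cite{BEL}, who point out how scarce such
computable examples are.

The second one is the model of Kipnis, Marchioro and Presutti (KMP)
\cite{KMP}, in which neighboring oscillators redistribute their energy
uniformly at random. Let $\alpha<\beta$ be the temperatures of the
reservoirs. Bertini, Gabrielli and Lebowitz \cite{BGL} solved the
variational problem of the macroscopic theory for this model. They found
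that the cost of an energy profile $\gamma$ should be
\begin{equation}
\label{1-1}
V(\gamma) \;=\; \int_0^1 \Big\{ \frac{\gamma}{F} - 1 - \log
\frac{\gamma}{F} - \log \frac{F'}{\beta-\alpha} \Big\}\, dy\;,
\end{equation}
where $F$ is the increasing solution of
\begin{equation}
\label{1-2}
F'' \;=\; (F-\gamma)\, \frac{(F')^2}{F^2}\;, \qquad F(0)=\alpha\;,\quad
F(1)=\beta\;.
\end{equation}
See also \cite{TKL, SS}.

As far as we know, \eqref{1-1} has remained a prediction. Neither of
the routes followed for the exclusion process is available. No formula
for the steady state is known, and the standard proof of the dynamical
large deviations breaks down because the squares of the energies have no
exponential moments. Moreover, $V$ is not convex \cite{BGL}, so it
cannot be recovered from a Laplace transform. Formula \eqref{1-1} has
been proved for a different dynamics, the harmonic process, whose steady
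state is explicit \cite{CFGGT, CFFGR}; see \cite{GI} for another recent
approach based on exact representations. For the KMP model itself, De
Masi, Ferrari and Gabrielli \cite{DFG} showed that the steady state is a
mixture of product measures. The mixing parameter is a random
temperature profile, for which they proved a law of large numbers.

In this article we prove \eqref{1-1}. The temperatures of \cite{DFG}
evolve by random averaging, and we determine the stationary large
deviations of every symmetric, nearest-neighbor, order-preserving
process of this kind. The class contains the symmetric random average
process \cite{FF, KG, RM}. These dynamics are in general not reversible,
and their invariant measures are not known even in infinite volume.
Nevertheless, the rate function is a multiple of $-\int\log F'$, as was
predicted for related models of mass transport in \cite{CPM, DKP},
provided that an update never copies a value exactly. If copies occur
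with positive probability, however small, the prediction is false.

The proof works directly with the steady state. Any subsequential rate
function satisfies a Hamilton--Jacobi inequality at points where a
suitable test functional touches it, and this is enough to identify it.
The scheme belongs to the circle of ideas of \cite{FK, BJ}. The main new
ingredient is the test functional, which confines the profile to a thin
corridor around an auxiliary Lipschitz profile.

\section{Notation and Results}
\label{sec2}

Throughout, $b_N\in(0,1]$ is a sequence such that $N b_N\to\infty$. The
bonds $x=0,\dots,N$ carry independent Poisson clocks, of rate $1$ if
$1\le x<N$ and of rate $b_N$ if $x=0$ or $x=N$. The classical choice is
$b_N=1$.

\smallskip\noindent{\bf The model.} Fix $0<\alpha<\beta$ and $\kappa>0$.
Denote by $\nu_T$ the gamma law with shape $\kappa$ and mean $T$. For a
vector $T$, the same symbol stands for the product of these laws. A
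configuration is a vector of energies $\zeta\in\bb R_+^N$.

When bond $1\le x<N$ rings, $(\zeta_x,\zeta_{x+1})$ is replaced by
$(Us,(1-U)s)$, where $s=\zeta_x+\zeta_{x+1}$ and $U$ is an independent
Beta$(\kappa,\kappa)$ variable. When bond $0$ rings, a variable $\xi$
with law $\nu_\alpha$ is drawn and $\zeta_1$ is replaced by
$U(\zeta_1+\xi)$. Bond $N$ acts in the same way on $\zeta_N$, with
$\beta$ in place of $\alpha$. We also allow the variant in which the
boundary energy is replaced by $\xi$ itself. The KMP model is the case
$\kappa=1$.

The difference of two copies driven by the same randomness is
transported by the updates and absorbed at the ends. Hence there is at
most one stationary state. It exists by Lemma \ref{l-mix}, and we denote
it by $\mu_N$.

\smallskip\noindent{\bf The free energy.} Let $\ms M$ be the space of
finite non-negative measures on $[0,1]$ with the weak topology, and let
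$\pi_N=N^{-1}\sum_x\zeta_x\,\delta_{x/N}$. For $\gamma\in\ms M$, write
$\<\gamma,g\>=\int g\,d\gamma$, and let $\gamma_{\rm ac}$ be the density
of the absolutely continuous part of $\gamma$. Let $\mc F$ be the set of
$T\in C^1([0,1])$ such that $\alpha\le T\le\beta$ and $T'>0$. Define
\begin{equation}
\label{2-1}
\ms G(\gamma,T) = \<\gamma,1/T\> - \int_0^1\Big\{1+\log
\frac{\gamma_{\rm ac}}{T}+\log\frac{T'}{\beta-\alpha}\Big\}\,dy\;,
\qquad V(\gamma)=\inf_{T\in\mc F}\ms G(\gamma,T)\;.
\end{equation}
We will use the classical variational formula for the entropy,
\begin{equation}
\label{2-2}
-1-\int_0^1\log\gamma_{\rm ac}\,dy \;=\;
\sup_g\Big\{\int_0^1\log g\,dy-\<\gamma,g\>\Big\}\;,
\end{equation}
where $g$ runs over the positive continuous functions.

\smallskip\noindent{\bf Averaging processes.} Let $(v,w)$ be a random
vector with the same law as $(w,v)$, such that
\[
v\ge0\;,\quad w\ge0\;,\quad v+w\le1\;,\quad \E[(v-w)^2]>0\;.
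\]
Let $u$ be a random variable with values in $[0,1]$ and positive mean.
A configuration is a vector $\theta$ with
$0\le\theta_1\le\dots\le\theta_N\le1$. Set $\theta_0=0$,
$\theta_{N+1}=1$ and $m_x=\theta_{x+1}-\theta_x$ for $0\le x\le N$.

When bond $1\le x<N$ rings, an independent copy of $(v,w)$ is drawn and
\[
(\theta_x,\theta_{x+1})\;\longrightarrow\;
(\theta_x+v\,m_x\,,\ \theta_{x+1}-w\,m_x)\;.
\]
Bond $0$ replaces $\theta_1$ by $\theta_1-u\,m_0$, and bond $N$ replaces
$\theta_N$ by $\theta_N+u\,m_N$. These moves preserve the order. Denote
the generator by $L_N$. A stationary state $\bb M_N$ exists by
compactness. It is unique because the difference of two coupled copies
is again absorbed at the ends. Let
\begin{equation}
\label{2-3}
\kappa\;=\;\frac{2\,\E[v(1-v)]}{\E[(v-w)^2]}\;\cdot
\end{equation}
If $v=1-w$ has the Beta$(\kappa,\kappa)$ law, the right-hand side of
\eqref{2-3} equals $\kappa$, so the notation is consistent.

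Let $\ms P$ be the set of non-decreasing functions $F:[0,1]\to[0,1]$
with the $L^1$ distance. It is a compact metric space. To a
configuration $\theta$ we associate the function $\Theta\in\ms P$ equal
to $\theta_x$ on $I_x=((x-1)/N,x/N]$. Let
\[
S(F)\;=\;-\int_0^1\log F'(y)\,dy\;\in\;[0,\infty]\;,
\]
where $F'$ is the almost everywhere derivative. Apply \eqref{2-2} to the
probability measure on $[0,1]$ with distribution function $F$ to see
that $S$ is lower semicontinuous.

\smallskip\noindent{\bf Main results.}

\begin{theorem}
\label{t-kmp}
Under $\mu_N$, the empirical energy $\pi_N$ satisfies a large deviations
principle in $\ms M$ with speed $N$ and rate function $\kappa V$. That
is, $V$ has compact level sets, and for each closed set $\mc C$ and each
open set $\mc O$,
\[
\limsup_{N\to\infty}\frac1N\log\mu_N[\pi_N\in\mc C]\le
-\kappa\inf_{\mc C}V\;,\qquad
\liminf_{N\to\infty}\frac1N\log\mu_N[\pi_N\in\mc O]\ge
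-\kappa\inf_{\mc O}V\;.
\]
\end{theorem}

\begin{theorem}
\label{t-av}
\textup{(a)} If $\Pb[v=1]=0$, then under $\bb M_N$ the profile $\Theta$
satisfies a large deviations principle in $\ms P$ with speed $N$ and
rate function $\kappa S$, where $\kappa$ is given by \eqref{2-3}.

\textup{(b)} If $\Pb[v=1]>0$, then
$\bb M_N[\theta_1=\theta_N]\ge e^{-CN}$ for some finite $C$. In
particular, the large deviations upper bound fails for every positive
multiple of $S$.
\end{theorem}

\begin{remark}
If $\gamma$ has a positive continuous density, \eqref{2-1} coincides
with \eqref{1-1}. Indeed, in the variable $s=\log T$ the functional
$\ms G(\gamma,\cdot)$ equals $\int(\gamma e^{-s}-\log s')$ plus a
constant, and is strictly convex. Equation \eqref{1-2} reads
$(1/s')'=\gamma e^{-s}$, and is solved by shooting in $s'(0)$. At the
solution, the first variation reduces to the boundary term
$\delta s(0)/s'(0)-\delta s(1)/s'(1)$. This term is non-negative in
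every direction that points into $\mc F$.
\end{remark}

\begin{remark}
The increments $(m_x)$ form a conservative system, in which a site sends
fractions $v$ and $w$ of its mass to its two neighbors. Theorem
\ref{t-av}(a) says that its large deviations are those of independent
gamma variables of shape $\kappa$ conditioned on their sum. This holds
although the steady state may be far from a product at the microscopic
scale. In the KMP case, for instance, every bulk update empties a site.
\end{remark}

\begin{remark}
The reservoirs leave no trace on the rate functions as long as
$Nb_N\to\infty$. We do not treat the critical contacts $b_N\sim1/N$,
which are the analogue of those in \cite{DHS, BEL}, nor the dynamical
large deviations.
\end{remark}

The article is organized as follows. Section \ref{sec3} explains the
strategy. Section \ref{sec4} derives the Hamilton--Jacobi inequality,
and Section \ref{sec5} constructs the main test functional. Theorems
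\ref{t-av} and \ref{t-kmp} are proved in Sections \ref{sec6} and
\ref{sec7}, respectively. Appendix \ref{secA} contains an elementary
inequality.

\section{Sketch of the proof of Theorem \ref{t-av}}
\label{sec3}

This section is informal. Suppose that $\Theta$ has rate function
$\kappa\Sigma$, and let $\psi$ be a functional on $\ms P$. The measure
$e^{\kappa N\psi}\,\bb M_N$, once normalized, concentrates at a
maximizer $f$ of $\psi-\Sigma$. Expanding the identity
$\int L_Ne^{\kappa N\psi}\,d\bb M_N=0$ should then give
$\ms H(f,p)=0$, where $p$ is the functional derivative of $\psi$ at $f$
and
\begin{equation}
\label{3-1}
\ms H(f,p)\;=\;\int_0^1\big\{-p'f'+p^2\,(f')^2\big\}\,dy\;.
\end{equation}
The derivative of $S$ is $(1/F')'$, and $\ms H(F,(1/F')')=0$. We
therefore expect that $\Sigma=S$. There are two obstacles.

The first is that the expansion produces sums of $m_x^2$, and we do not
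know the local law of the increments. We remove these sums with a
quadratic corrector which is negligible at the exponential scale.

The second is that $f$ may have jumps, at which the expansion is
meaningless. Jumps cost nothing according to $S$, and Theorem
\ref{t-av}(b) shows that they can really change the answer. For the
inequality $\Sigma\le S$ this is harmless, because concave quadratic
functionals suffice. Following \cite{BDGJL03, BEL}, we move their center
along the heat flow.

For the inequality $\Sigma\ge S$, we need a functional close to $S$
whose exponential decreases on average when a jump of any size is
updated. Weights of the form $\prod_x(c-\theta_x)^{-\ve}$ with small
$\ve$ have this property. We therefore trap $F$ between two barriers,
obtained by shifting an auxiliary profile $G$ up and to the left, and
down and to the right. We then charge $G$ its entropy and minimize over
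$G$. The horizontal shift allows $G$ to remain Lipschitz where $F$
jumps. The shift commutes with the Laplacian, which leads to the
required inequality for $\ms H$.

\section{The Hamilton--Jacobi inequality}
\label{sec4}

In this section and the next we assume that $\Pb[v=1]=0$. Then
$\E[v(1-v)]>0$, so that $0<\kappa<\infty$.

Every sequence of probability measures on a compact metric space has a
subsequence along which a large deviations principle holds with a lower
semicontinuous rate function \cite[Lemma 4.1.23]{DZ}. Fix such a
subsequence for the laws of $\Theta$, and denote the rate function by
$\kappa\Sigma$. Note that $\min\Sigma=0$. Until the end of the proof of
Theorem \ref{t-av}(a), limits in $N$ are taken along this subsequence.

Let $\ms P_1$ be the set of $f\in\ms P$ which belong to the Sobolev
space $H^1(0,1)$ and satisfy $f(0)=0$, $f(1)=1$. For $F\in\ms P$, let
$\Gamma(F)$ be the graph of $F$, completed by vertical segments into a
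curve from $(0,0)$ to $(1,1)$. Let $\Gamma^r(F)$ be its
$r$-neighborhood in $[0,1]^2$.

\begin{definition}
\label{d-test}
Let $\sigma\in\{-1,1\}$. A continuous function $\psi:\ms P\to\bb R$ is a
\emph{test functional of sign $\sigma$} if there are $r,c>0$ and
functions $k=k^F(y,z)$ on $\Gamma^r(F)$, $F\in\ms P$, with the following
properties.
\begin{itemize}
\item[(a)] The derivatives $k_z$, $k_{zz}$, $k_{zy}$ are continuous and
bounded uniformly in $F$. If $F_n\to F$, they converge uniformly on
$\Gamma^{r/2}(F)$.
\item[(b)] If $\Gamma(\tilde F)\subset\Gamma^r(F)$, then
\[
\sigma\,\{\psi(\tilde F)-\psi(F)\}\;\le\;\sigma\int_0^1
\{k^F(y,\tilde F(y))-k^F(y,F(y))\}\,dy\;.
\]
\item[(c)] $\sigma k_{zz}\ge c$, $\;\sigma(k_{zz}-k_z^2)\ge c$, and
$k_z(0,0)=k_z(1,1)=0$.
\item[(d)] If $\{y\}\times[a,b]\subset\Gamma(F)$ and $m=b-a$, then
$\sigma\,\E[e^{\kappa Y}-1]\le-c\,m^2$, where
\[
Y\;=\;k(y,a+vm)-k(y,a)+k(y,b-wm)-k(y,b)\;.
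\]
\end{itemize}
\end{definition}

\begin{proposition}
\label{p-hj}
Let $\psi$ be a test functional of sign $\sigma$. Then $\psi-\Sigma$ has
a maximizer $f$ which belongs to $\ms P_1$ and satisfies
\[
\sigma\,\ms H(f,p)\;\ge\;0\;,\qquad\text{where}\quad
p(y)=k^f_z(y,f(y))\;.
\]
\end{proposition}

\begin{proof}
For a positive continuous function $\Phi$ of the configuration, denote
by $\bb M_N^\Phi$ the probability measure proportional to
$\Phi\,\bb M_N$. Stationarity gives
\begin{equation}
\label{4-1}
\int\frac{L_N\Phi}{\Phi}\;d\bb M_N^\Phi\;=\;0\;.
\end{equation}
Let
\[
\mc E(\theta)\;=\;N\sum_{x=1}^{N-1}m_x^2\;+\;Nb_N\,(m_0^2+m_N^2)\;.
\]
Below, $C$ and $c'$ are positive constants independent of $N$ and
$\theta$. One update moves $\Gamma(\Theta)$ by at most $1/N$, so
condition (b) applies with $F=\Theta$ for large $N$.

\smallskip\noindent{\it Step 1: some maximizer belongs to $\ms P_1$.}
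Take $\Phi=e^{\kappa N\psi(\Theta)}$ and $k=k^\Theta$. Let $\tilde\Theta$
be the result of an update at a bulk bond $x$. By (a) and (b),
\[
\sigma N\{\psi(\tilde\Theta)-\psi(\Theta)\}\;\le\;\sigma Y+Cm_x/N\;,
\]
where $Y$ is as in (d), with $y=x/N$, $a=\theta_x$ and
$b=\theta_{x+1}$. As $Y$ is bounded, (d) shows that this bond
contributes at most $-c\,m_x^2+Cm_x/N$ to $\sigma L_N\Phi/\Phi$.

For bond $0$ the same bound holds with $Y=k(0,(1-u)m_0)-k(0,m_0)$. By
(c), $\sigma k_z(0,z)\ge cz$, so that $\sigma Y\le-c\,u\,m_0^2/2$. This
bond therefore contributes at most $b_N(-c'm_0^2+Cm_0/N)$. Bond $N$ is
similar. Since $\sum_xm_x=1$,
\[
\sigma N\,L_N\Phi/\Phi\;\le\;C-c'\mc E\;.
\]

By \eqref{4-1}, the expectation of $\mc E$ under $\bb M_N^\Phi$ is
bounded. By the large deviations principle and the continuity of
$\psi$, the law of $\Theta$ under $\bb M_N^\Phi$ concentrates near the
set of maximizers of $\psi-\Sigma$. Hence some maximizer $f$ is a limit
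point of profiles with bounded $\mc E$. Since $Nb_N\to\infty$, it belongs
to $\ms P_1$.

\smallskip\noindent{\it Step 2: a perturbed functional.} Fix this $f$.
Let $\delta=c/2$ and
\[
q(y)=k^f_{zz}(y,f(y))-\delta\;,\qquad A=\sigma\,(q-p^2)\;.
\]
The function $A$ is continuous, and $A\ge c/2$ by (c). Fix
$\chi\in C_c^\infty(0,1)$ with $0\le\chi<A$. Let
$n=\lfloor\sqrt N\rfloor$, $B_j=\{j+1,\dots,j+n\}$ and
$\chi_j=\chi(j/N)$. Denote by $\bar\theta_j$ and $\bar m_j$ the averages
of $\theta_x$ and $m_x$ over $B_j$. In the spirit of the perturbed test
function method \cite{Ev}, set
\begin{gather*}
\mc C(\theta)\;=\;-\frac{\sigma}{2n}\sum_j\chi_j\sum_{x\in B_j}
(\theta_x-\bar\theta_j)^2\;,\\
\Phi\;=\;\exp\Big\{\kappa\Big[N\psi(\Theta)
-\frac{\delta N}2\|\Theta-f\|_2^2+\mc C(\theta)\Big]\Big\}\;.
\end{gather*}
Since $\theta$ is monotone,
$|\mc C|\le C\sum_j(\theta_{j+n}-\theta_j)\le Cn$. Thus, for each
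$\rho>0$, the event $\|\Theta-f\|_1>\rho$ has exponentially small
$\bb M_N^\Phi$-probability.

Moreover, $\sigma L_N\Phi/\Phi\le CN$ everywhere. This is obvious for
$\sigma=-1$. For $\sigma=1$ it holds because, by (a) and (b), one update
increases $\log\Phi$ by at most a constant. Hence, by \eqref{4-1} and a
diagonal argument, there are configurations $\theta=\theta^N$ such that
\begin{equation}
\label{4-2}
\Theta\to f\quad\text{and}\quad
\liminf_{N\to\infty}\;\sigma N\,\frac{L_N\Phi}{\Phi}(\theta)\;\ge\;0\;.
\end{equation}
The convergence is uniform because $f$ is continuous, $f(0)=0$ and
$f(1)=1$. In particular $\max_{0\le x\le N}m_x\to0$.

\smallskip\noindent{\it Step 3: expansion.} We work at the
configurations \eqref{4-2}. All terms $o(\cdot)$ are uniform in $x$. Let
\[
J_x(z)=N\int_{I_x}\Big\{k^\Theta(y,z)-\frac\delta2\,(z-f(y))^2\Big\}dy\;,
\qquad \Psi(\tilde\theta)=\sum_xJ_x(\tilde\theta_x)+\mc C(\tilde\theta)\;.
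\]
Denote by $Y_x$ the increment of $\Psi$ when bond $x$ of $\theta$ is
updated. By (b), the contribution of this bond to $\sigma L_N\Phi/\Phi$
is at most its rate times $\sigma\E[e^{\kappa Y_x}-1]$.

Let $P_x=\partial_x\Psi(\theta)$, and write $p_x=p(x/N)$, with the same
convention for $q$, $A$ and $\chi$. We have
\[
\partial_x\mc C=-\frac\sigma n\sum_{j:\,x\in B_j}\chi_j\,
(\theta_x-\bar\theta_j)\;.
\]
Therefore, by (a), $P_x=p_x+o(1)$. Along the segment joining $\theta$ to
its update at bond $x$, the derivatives $\partial_x^2\Psi$ and
$\partial_{x+1}^2\Psi$ equal $q_x-\sigma\chi_x+o(1)$, while
$\partial_x\partial_{x+1}\Psi=o(1)$. Shifting the index $j$ in the
formula for $\partial_{x+1}\mc C$ yields
\begin{equation}
\label{4-3}
P_{x+1}-P_x=R_x+(q_x-\sigma\chi_x+o(1))\,m_x
+\frac\sigma n\sum_{j:\,x\in B_j}\chi_j\,\bar m_j+o(1/N)\;,
\end{equation}
where $R_x=J'_{x+1}(\theta_x)-J'_x(\theta_x)$. The number $NR_x$ is a
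weighted average of $k^\Theta_{zy}(\cdot,\theta_x)+\delta f'$ over
$I_x\cup I_{x+1}$. Viewed as a step function, it converges in $L^2$ to
\[
k^f_{zy}(\cdot,f)+\delta f'\;=\;p'-qf'\;.
\]

For a bulk bond, Taylor's formula gives
\[
Y_x=m_x(vP_x-wP_{x+1})+\tfrac12\,m_x^2\,(v^2+w^2)\,(q_x-\sigma\chi_x)
+o(m_x^2)\;.
\]
Let $\mf a=\E[v(1-v)]/\E[v]>0$. By \eqref{2-3},
$\kappa\,\E[(v-w)^2]=2\mf a\,\E[v]$, so that
\[
\frac{\E[e^{\kappa Y_x}-1]}{\kappa\,\E[v]}
=-m_x(P_{x+1}-P_x)+\big\{(1-\mf a)(q_x-\sigma\chi_x)+\mf a\,p_x^2
+o(1)\big\}\,m_x^2\;.
\]
Insert \eqref{4-3} and sum over the bulk bonds to obtain
\begin{equation}
\label{4-4}
\begin{aligned}
\frac{\sigma N}{\kappa\,\E[v]}\sum_{x=1}^{N-1}\E[e^{\kappa Y_x}-1]
\;=\;&-\sigma N\sum_xm_xR_x-\mf aN\sum_x(A_x-\chi_x)\,m_x^2\\
&-N\sum_j\chi_j\,\bar m_j^2+o(1)\,(1+\mc E)\;.
\end{aligned}
\end{equation}

The corrector $\mc C$ is not affected by bond $0$. Since
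$k^\Theta_z(0,0)=0$ and $\sup_{I_1}f=o(N^{-1/2})$, for $0\le z\le m_0$
we have
\[
J_1'(z)=(q(0)+o(1))\,z+o(N^{-1/2})\;.
\]
As $p(0)=0$, we have $\sigma q(0)=A(0)>0$. It follows that
$\sigma\E[e^{\kappa Y_0}-1]\le-c'm_0^2+o(1/N)$. The same bound holds at
bond $N$, with $m_N$ in place of $m_0$.

\smallskip\noindent{\it Step 4: conclusion.} The previous step shows
that $\sigma NL_N\Phi/\Phi\le C\sqrt{\mc E}-c'\mc E+o(1)$. By
\eqref{4-2}, $\mc E$ is bounded. The step functions $Nm_x$, $1\le x<N$,
thus converge weakly in $L^2$ to $f'$. So do the step functions
$N\bar m_j$ on the support of $\chi$. Discard the second sum in
\eqref{4-4} and use the weak lower semicontinuity of the third one. By
\eqref{4-2},
\[
0\;\le\;-\sigma\int_0^1(p'-qf')\,f'\,dy-\int_0^1\chi\,(f')^2\,dy\;.
\]
Let $\chi$ increase to $A$. The right-hand side converges to
$\sigma\ms H(f,p)$.
\end{proof}

\section{The Euler--Lagrange equation for the regularized entropy}
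\label{sec5}

Fix $\lambda,\ell\in(0,1)$ and $0<\ve\le\lambda\ell/4$. We extend each
$F\in\ms P$ to a non-decreasing function on $\bb R$ by the rules
\[
F(-y)=-F(y)\;,\qquad F(y+2)=F(y)+2\;,
\]
and we set $F_\pm(y)=F(y\pm\ell)\pm\ell$. Let $\mc B$ be the set of
$G\in C^1([0,1])$ with $G(0)=0$, $G(1)=1$ and $G'>0$. For $F\in\ms P$
and $G\in\mc B$, define
\begin{equation}
\label{5-1}
\begin{aligned}
\ms J(F,G)\;&=\;\lambda S(G)-\ve\int_0^1\{\log(G-F_-)+\log(F_+-G)\}\,dy\\
&=\;\lambda S(G)-\ve\int_0^1\{\log(G_+-F)+\log(F-G_-)\}\,dy\;,
\end{aligned}
\end{equation}
with the convention $\log t=-\infty$ for $t\le0$. The two expressions
agree. Indeed, by reflection the integrals are those of $\log(G-F_-)$
and $\log(G_+-F)$ over a full period, and these two functions are
translates of each other. Our test functional is
\begin{equation}
\label{5-2}
\psi(F)\;=\;\inf_{G\in\mc B}\ms J(F,G)\;.
\end{equation}

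\begin{lemma}
\label{l-el}
Let $\eta=\exp\{-24/(\ve\ell^2)\}$. For each $F\in\ms P$, the infimum
\eqref{5-2} is attained at a unique $G=G^F$. The function $1/G'$ is
Lipschitz, and almost everywhere on $\bb R$
\begin{equation}
\label{5-3}
\lambda\Big(\frac1{G'}\Big)'\;=\;\frac{\ve}{G-F_-}-\frac{\ve}{F_+-G}\;\cdot
\end{equation}
Moreover,
\begin{equation}
\label{5-4}
G'\le\frac4\ell\;,\qquad F_-+\eta\le G\le F_+-\eta\;,\qquad
\int_0^1\Big\{\frac{\ve}{G-F_-}+\frac{\ve}{F_+-G}\Big\}\,dy\le\frac6\ell\;\cdot
\end{equation}
The maps $F\mapsto G^F\in C^1([0,1])$ and $F\mapsto\psi(F)$ are
continuous.
\end{lemma}

\begin{proof}
Let $\phi(t)=1/\max\{t,\eta\}$. We first solve the truncated equation
\begin{equation}
\label{5-5}
\lambda\,(1/G')'\;=\;\ve\,\phi(G-F_-)-\ve\,\phi(F_+-G)
\end{equation}
by a fixed point argument, as in \cite{BDGJL03, BEL}. Given
$G\in C([0,1])$, let $R$ be the primitive of the right-hand side, divided
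by $\lambda$, with $R(0)=0$. Its Lipschitz constant is at most
$\ve/(\lambda\eta)$. Hence $\int_0^1(a+R)^{-1}$ diverges as
$a\downarrow-\min R$, uniformly in $G$. There is thus a unique $a$ for
which this integral equals $1$, and $a+R$ is bounded below by a positive
constant independent of $G$.

The map $G\mapsto\int_0^{\,\cdot}(a+R)^{-1}$ is continuous from
$C([0,1])$ into a compact convex set of uniformly Lipschitz functions. By
Schauder's theorem it has a fixed point $G\in\mc B$. Both sides of
\eqref{5-5} are odd and $2$-periodic, so the equation holds on $\bb R$.

\smallskip\noindent{\it Claim 1: the integral bound holds with $\phi$.}
Let
\[
G_0(y)=\Big(1-\frac\ell2\Big)\frac1{2\ell}\int_{y-\ell}^{y+\ell}F
\;+\;\frac\ell2\,y\;.
\]
Then $G_0(0)=0$, $G_0(1)=1$ and $G_0'>0$. On $[0,1]$, both $G_0-F_-$ and
$F_+-G_0$ are at least $\ell/2$. Multiply \eqref{5-5} by $G_0-G$ and
integrate by parts. Since $t\phi(t)\le1$,
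\[
\int_0^1\Big\{\lambda\frac{G_0'}{G'}+\ve\,\phi(G-F_-)\,(G_0-F_-)
+\ve\,\phi(F_+-G)\,(F_+-G_0)\Big\}dy\;\le\;\lambda+2\ve\;\le\;3\;.
\]
Therefore $\ve\int_0^1\{\phi(G-F_-)+\phi(F_+-G)\}\le6/\ell$. By
reflection, the left-hand side is the integral of $\ve\,\phi(G-F_-)$
over a period.

\smallskip\noindent{\it Claim 2: $G'\le4/\ell$.} Fix $y_0$, and suppose
that $G(y_0)\le F(y_0)$. By monotonicity, $F_+-G\ge\ell$ on
$(y_0-\ell,y_0)$. On this interval $\lambda(1/G')'\ge-\ve/\ell$, and so
\[
1/G'\;\le\;1/G'(y_0)+\ve/\lambda\;\le\;1/G'(y_0)+\ell/4\;.
\]
Since $G$ increases by at most $2$ on the interval, we get
$1/G'(y_0)+\ell/4\ge\ell/2$. If $G(y_0)>F(y_0)$, argue in the same way
on $(y_0,y_0+\ell)$, where $G-F_-\ge\ell$.

\smallskip\noindent{\it Claim 3: the truncation is inactive.} Suppose
that $(G-F_-)(y_0)\le\eta$. As $F$ is non-decreasing, Claim 2 gives
$(G-F_-)(y_0+t)\le\eta+4t/\ell$ for $t\ge0$. Hence
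\[
\ve\int_{y_0}^{y_0+1}\phi(G-F_-)\,dy\;\ge\;\frac{\ve\ell}4
\log\Big(1+\frac4{\ell\eta}\Big)\;>\;\frac6\ell\;,
\]
which contradicts Claim 1. Thus $G-F_->\eta$ on $\bb R$, and
$F_+-G>\eta$ by reflection.

\smallskip
We have proved \eqref{5-3} and \eqref{5-4}. Equation \eqref{5-3} is the
Euler--Lagrange equation of the strictly convex functional
$\ms J(F,\cdot)$, so $G$ is its unique minimizer. The functions $1/G'$
are uniformly Lipschitz, are bounded below by $\ell/4$, and take the
value $1$. The family $\{G^F\}$ is therefore relatively compact in
$C^1$. If $F_n\to F$, every limit point of $G^{F_n}$ solves \eqref{5-3},
and so equals $G^F$. By dominated convergence, $\psi(F_n)\to\psi(F)$.
\end{proof}

\begin{lemma}
\label{l-test}
If $\ve$ is small enough, depending on $\lambda$, $\ell$ and the law of
$(v,w)$, then $\psi$ is a test functional of sign $+1$, with
\[
k^F(y,z)=-\ve\log(G_+(y)-z)-\ve\log(z-G_-(y))\;,\qquad G=G^F\;.
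\]
\end{lemma}

\begin{proof}
By \eqref{5-4}, the quantities $G_+(y)-z$ and $z-G_-(y)$ belong to
$[\eta,3]$ on $\Gamma(F)$. They belong to $[\eta/2,3]$ on $\Gamma^r(F)$
for some $r>0$ independent of $F$. Condition (a) of Definition
\ref{d-test} then follows from Lemma \ref{l-el}. Condition (b) is the
inequality $\psi(\tilde F)\le\ms J(\tilde F,G^F)$.

For (c), note that $k_z^2\le\ve k_{zz}$ and $k_{zz}\ge\ve/9$. Moreover,
$k_z$ vanishes at $(0,0)$ and $(1,1)$ because the graph of $G$ is
symmetric about these points.

For (d), write $Y=Y_++Y_-$ according to the two terms of $k$. Then
$e^{\kappa Y}\le(e^{2\kappa Y_+}+e^{2\kappa Y_-})/2$. With
$s=2\kappa\ve$ and $t=m/(G_+(y)-a)$,
\[
e^{2\kappa Y_+}=(1-vt)^{-s}\Big(1+\frac{wt}{1-t}\Big)^{-s}\;.
\]
The same formula holds for $Y_-$, with $v$ and $w$ interchanged and
$t=m/(b-G_-(y))$. In both cases $t\ge m/3$ and $1-t\ge\eta/3$. Thus
\[
(1-t)^{-s}\;\le\;9^\kappa e^{48\kappa/\ell^2}\;,
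\]
a bound which does not depend on $\ve$. Condition (d) follows from Lemma
\ref{l-jump}.
\end{proof}

\begin{lemma}
\label{l-sub}
There is a constant $C=C(\lambda,\ell)$ such that the following holds
for all small $\ve$. If $f\in\ms P_1$, $G=G^f$ and
$p(y)=k^f_z(y,f(y))$, then
\[
\ms H(f,p)\;\le\;-\frac{\lambda(1-\lambda)}2\,D+C\ve^2\;,\qquad
\text{where}\quad D=\int_0^1\Big(\frac{G''}{G'}\Big)^2dy\;.
\]
\end{lemma}

\begin{proof}
Let $d_+=G_+-f$ and $d_-=f-G_-$. These functions are $2$-periodic and
locally in $H^1$, and $p=\ve/d_+-\ve/d_-$ is odd. Denote by $\<\cdot\>$
the mean over a period and by $\|\cdot\|$ the associated $L^2$ norm. The
integrand in \eqref{3-1} is even, so
$\ms H(f,p)=\<-p'f'\>+\|pf'\|^2$.

Set $u_\pm=d_\pm'/d_\pm$ and $W=\<u_+^2+u_-^2\>$. Since
$f'=G_+'-d_+'=G_-'+d_-'$,
\[
-p'f'=-(\ve/d_+)'\,G_+'+(\ve/d_-)'\,G_-'-\ve\,(u_+^2+u_-^2)\;.
\]
Integrate by parts and translate the first two terms by $\mp\ell$. By
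\eqref{5-3},
\begin{equation}
\label{5-6}
\<-p'f'\>=\Big\<G''\Big(\frac{\ve}{G-f_-}-\frac{\ve}{f_+-G}\Big)\Big\>
-\ve W=-\lambda D-\ve W\;.
\end{equation}

Next, $pf'=a_+-a_--\ve(u_++u_-)$, where $a_\pm=\ve G_\pm'/d_\pm>0$. The
functions $a_+$ and $a_-$ are translates of
\[
\tilde a_+=\frac{\ve G'}{G-f_-}\qquad\text{and}\qquad
\tilde a_-=\frac{\ve G'}{f_+-G}\;,
\]
respectively. By \eqref{5-3}, $\tilde a_+-\tilde a_-=-\lambda G''/G'$.
The two denominators add up to at least $2\ell$, so that
$\min\{\tilde a_+,\tilde a_-\}\le4\ve/\ell^2$ by \eqref{5-4}. Therefore
\[
\|a_+-a_-\|\le\<a_+^2+a_-^2\>^{1/2}
=\<\tilde a_+^2+\tilde a_-^2\>^{1/2}\le\|\tilde a_++\tilde a_-\|
\le\lambda\sqrt D+8\ve/\ell^2\;.
\]
By Young's inequality,
\[
\|pf'\|^2\;\le\;\frac{\lambda(1+\lambda)}2\,D+C\ve^2(1+W)\;.
\]
Add this to \eqref{5-6}, and take $\ve\le1/C$.
\end{proof}

\section{The rate function}
\label{sec6}

\subsection{Lower bound for the rate function}

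\begin{lemma}
\label{l-low}
If $\Pb[v=1]=0$, then $\Sigma\ge S$.
\end{lemma}

\begin{proof}
Fix $\lambda$ and $\ell$, and let $\psi$ be given by \eqref{5-2} with a
small $\ve$. By Lemma \ref{l-test}, Proposition \ref{p-hj} provides a
maximizer $f\in\ms P_1$ of $\psi-\Sigma$ with $\ms H(f,p)\ge0$. By Lemma
\ref{l-sub}, $D\le C\ve^2$.

The function $\log(G^f)'$ vanishes somewhere, so that
$S(G^f)\le\sqrt D\le C\ve$. By Jensen's inequality and the last bound in
\eqref{5-4},
\[
\sup_{\ms P}\,(\psi-\Sigma)\;\le\;\psi(f)\;\le\;
C\ve+2\ve\log\frac3{\ve\ell}\;\cdot
\]
On the other hand, for every $F\in\ms P$, the arguments of the
logarithms in \eqref{5-1} are at most $3$. Hence
$\psi(F)\ge\lambda S(G^F)-2\ve\log3$. Letting $\ve\to0$, we obtain
\[
\Sigma(F)\;\ge\;\lambda\,\inf\{S(G):G\in\mc B\,,\ F_-\le G\le F_+\}\;.
\]
As $\ell\to0$, the functions $G$ in this set converge to $F$ in $L^1$.
By lower semicontinuity, $\Sigma(F)\ge\lambda S(F)$. Let $\lambda\to1$.
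\end{proof}

\subsection{Upper bound for the rate function, the heat flow}

\begin{lemma}
\label{l-up}
If $\Pb[v=1]=0$, then $\Sigma\le S$.
\end{lemma}

\begin{proof}
Let $K>0$, and let $\varrho\in\ms P_1$ be smooth. The functional
$F\mapsto-(K/2)\|F-\varrho\|_2^2$ is a test functional of sign $-1$,
with $k(y,z)=-(K/2)(z-\varrho(y))^2$. Conditions (a)--(c) are clear, and
(d) holds because
\[
\E[e^{\kappa Y}-1]\;\ge\;\kappa\,\E[Y]\;=\;\kappa K\,\E[v(1-v)]\,m^2\;.
\]
By Proposition \ref{p-hj}, $\Sigma+(K/2)\|\cdot-\varrho\|_2^2$ has a
minimizer $f\in\ms P_1$ such that, with $e=f-\varrho$ and $p=-Ke$,
\begin{equation}
\label{6-1}
\ms H(f,p)=K\int_0^1(e')^2+\int_0^1p\,\varrho''+\int_0^1p^2(f')^2\;\le\;0\;.
\end{equation}
Denote the minimal value by $M_K(\varrho)$.

Take first the linear profile $\bar\varrho(y)=y$. Then \eqref{6-1}
forces $e=0$, so that $M_K(\bar\varrho)=\Sigma(\bar\varrho)$ for every
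$K$. Letting $K\to0$ shows that this number is $\min\Sigma=0$.

Now fix $F\in\ms P$. Let $\varrho_t$ be the solution of the heat
equation with initial condition $F$ and boundary values $0$ and $1$. Its
derivative $\varrho_t'$ solves the Neumann heat equation, starting from
the probability measure with distribution function $F$. By Jensen's
inequality, $S(\varrho_t)\le S(F)$. Moreover, with
$g_t=\varrho_t''/\varrho_t'$, an integration by parts gives
\[
\frac{d}{dt}S(\varrho_t)=-\int_0^1g_t^2\;.
\]
Fix $t_0>0$. For $t\ge t_0$, the function $\varrho_t'$ is bounded above
and away from zero, $\varrho_t''$ is bounded, and $\|g_t'\|_\infty$
decays exponentially. The constants below depend only on $t_0$ and $F$.

The function $M(t)=M_K(\varrho_t)$ is Lipschitz on $[t_0,\infty)$. Let
$t$ be a point of differentiability, and let $f$, $e$, $p$ be as in
\eqref{6-1} for $\varrho=\varrho_t$. Then $M'(t)=\int p\,\varrho''$.

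We first estimate $e$. Since $e$ vanishes at both ends,
$\int|e|f'=\int|e|\varrho'\ge c\|e\|_1$. By Schwarz inequality and
\eqref{6-1},
\[
c^2K^2\|e\|_1^2\;\le\;\int_0^1p^2(f')^2\;\le\;CK\|e\|_1\;,
\]
so that $\|e\|_1\le C/K$. As $e'\ge-C$ and $e(0)=e(1)=0$, we have
$\|e\|_\infty^2\le C\|e\|_1$. Hence $K\|e\|_2^2\le CK^{-1/2}$.

By \eqref{6-1} and the inequality $p^2(f')^2\ge-2pgf'-g^2$,
\[
M'(t)\ge2\int p\,\varrho''+\int p^2(f')^2\ge-2\int p\,g\,e'-\int g^2
=-K\int g'e^2-\int g^2\;.
\]
Integrate from $t_0$ to $\infty$. Since $M(t)\to M_K(\bar\varrho)=0$ and
$S(\varrho_t)\to0$,
\[
M_K(\varrho_{t_0})\;\le\;S(\varrho_{t_0})+CK^{-1/2}\;.
\]
As $K\to\infty$, the left-hand side converges to
$\Sigma(\varrho_{t_0})$, by compactness and lower semicontinuity. Thus
$\Sigma(\varrho_{t_0})\le S(F)$. Finally, let $t_0\to0$ and use lower
semicontinuity once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-av}]
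By Lemmata \ref{l-low} and \ref{l-up}, every subsequence has a further
subsequence along which the large deviations principle holds with rate
function $\kappa S$. This proves (a).

For (b), run the stationary process during the time interval $[0,N-1]$.
Require that bonds $0$ and $N$ do not ring. For each $1\le j<N$, require
also that during $[j-1,j]$ bond $N-j$ rings exactly once, with $v=1$,
and that bond $N-j-1$ does not ring. These requirements hold with
probability at least $(e^{-4}\,\Pb[v=1])^N$.

An update with $v=1$ has $w=0$, so it copies $\theta_{x+1}$ to site $x$.
An update of a bond with $m_x=0$ has no effect. By induction,
$\theta_{N-j}=\dots=\theta_N$ at time $j$. This proves the estimate. The
last assertion holds because the constant profiles form a closed set on
which $S=\infty$.
\end{proof}

\section{From temperatures to energies}
\label{sec7}

The next lemma is due to \cite{DFG} for $\kappa=1$; see \cite{GRT} for
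general $\kappa$. We recall its short proof. Let $W$ be a
Beta$(\kappa,\kappa)$ variable. Consider the averaging process with
$(v,w)=(W,1-W)$ and $u=W$, or with $u=1$ for the second boundary
mechanism. Write $T(\theta)=\alpha+(\beta-\alpha)\theta$.

\begin{lemma}
\label{l-mix}
The measure $\int\nu_{T(\theta)}\,\bb M_N(d\theta)$ is stationary for
the energy process.
\end{lemma}

\begin{proof}
Under $\nu_T$ we may write $\zeta_x=T_xX_x$, where the $X_x$ are
independent with law $\nu_1$. The sum $Z=X_x+X_{x+1}$ is independent of
$W=X_{x+1}/Z$, which has the Beta$(\kappa,\kappa)$ law. After an update
of bond $x$, the two energies are
\[
\big[T_x+W(T_{x+1}-T_x)\big]\;\big(UZ,\,(1-U)Z\big)\;.
\]
The variables $UZ$ and $(1-U)Z$ are independent with law $\nu_1$, and
they are independent of $W$. The update therefore maps $\nu_{T(\theta)}$
to the mean of $\nu_{T(\tilde\theta)}$, where $\tilde\theta$ is the
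update of $\theta$. The same computation applies to the first boundary
mechanism, and the claim is obvious for the second one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-kmp}]
A variable $\zeta$ with law $\nu_T$ satisfies
\begin{equation}
\label{7-1}
E[e^{\kappa h\zeta}]=(1-hT)^{-\kappa}\qquad\text{if }hT<1\;.
\end{equation}
Taking $h=1/(2\beta)$ shows that $\pi_N$ is exponentially tight. It
remains to prove matching bounds on small neighborhoods of each
$\gamma\in\ms M$. These imply the large deviations principle, and show
that $V$ has compact level sets \cite[Theorem 4.1.11 and Lemma
1.2.18]{DZ}.

\smallskip\noindent{\it Lower bound.} Fix an open set $\mc O\ni\gamma$
and $T\in\mc F$ with $\ms G(\gamma,T)<\infty$. Let $\gamma_t$ be the
image of $\gamma$ under the Neumann heat semigroup. It has a positive
continuous density and belongs to $\mc O$ for small $t$. By Jensen's
inequality, $\limsup_{t\to0}\ms G(\gamma_t,T)\le\ms G(\gamma,T)$. We may
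therefore assume that $\gamma$ has a positive continuous density.

Let $F=(T-\alpha)/(\beta-\alpha)$, and suppose that
$\|\Theta-F\|_1<\delta$. The relative entropy of the product measure
with means $\gamma(x/N)$ with respect to $\nu_{T(\theta)}$ is at most
\[
\kappa N\,\{\ms G(\gamma,T)-S(F)+C\delta+o(1)\}\;.
\]
Under this product measure, $\pi_N\in\mc O$ with probability tending to
one. By the entropy inequality, Lemma \ref{l-mix} and Theorem
\ref{t-av}(a),
\[
\liminf_{N\to\infty}\frac1N\log\mu_N[\pi_N\in\mc O]\;\ge\;
-\kappa\,\{\ms G(\gamma,T)+C\delta\}\;.
\]
Let $\delta\to0$ and optimize over $T$.

\smallskip\noindent{\it Upper bound.} Fix a positive continuous function
$g$, and let
\[
V_g=\inf_{T\in\mc F}\Big\{\<\gamma,1/T-g\>+\int_0^1\Big(\log(gT)
-\log\frac{T'}{\beta-\alpha}\Big)dy\Big\}\;.
\]
This number is finite, and $\sup_gV_g=V(\gamma)$ by \eqref{2-2}. Fix
$\delta>0$. We claim that for each $F\in\ms P$ there are neighborhoods
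$\mc U$ of $F$ and $\mc O$ of $\gamma$ such that
\begin{equation}
\label{7-2}
\limsup_{N\to\infty}\frac1N\log\int_{\{\Theta\in\mc U\}}
\nu_{T(\theta)}[\pi_N\in\mc O]\;\bb M_N(d\theta)\;\le\;
-\kappa\,(V_g-\delta)\;.
\end{equation}
Since $\ms P$ is compact, the upper bound follows from this claim.

If $S(F)=\infty$, \eqref{7-2} follows from Theorem \ref{t-av}(a) and the
lower semicontinuity of $S$. Otherwise, set $F=1$ on $[1,\infty)$. Let
$\iota_\ve$ be a smooth probability density supported in $[\ve,2\ve]$,
and define
\[
F_\ve(y)=\ve y+(1-\ve)\int\iota_\ve(s)\,F(y+s)\,ds\;.
\]
Then $T_\ve=\alpha+(\beta-\alpha)F_\ve$ belongs to $\mc F$, and
$F_\ve\to F$ in $L^1$. By Jensen's inequality,
\[
S(F_\ve)\;\le\;\sup_{\ve\le s\le2\ve}\Big\{-\int_s^1
\log\big((1-\ve)F'\big)\,dy-s\log\ve\Big\}\;.
\]
The right-hand side tends to $S(F)$ because $\log F'$ is integrable.

Let $\mc U$ be the ball of radius $\ve^2$ centered at $F$. If
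$\Theta\in\mc U$, monotonicity gives
\[
\Theta(y)\;\le\;F(y+\ve)+\ve\;\le\;F_\ve(y)+2\ve\;.
\]
Let $h=1/T_\ve-g$. For such $\Theta$ and small $\ve$, we get
$1-h\,T(\Theta)\ge(g-C\ve)\,T(\Theta)>0$. Let $\mc O$ be the set of
measures $\gamma'$ with $\<\gamma',h\>>\<\gamma,h\>-\ve$. By \eqref{7-1}
and Chebyshev's inequality,
\[
-\frac1{\kappa N}\log\nu_{T(\theta)}[\pi_N\in\mc O]\;\ge\;
\<\gamma,1/T_\ve-g\>+\int_0^1\log(g\,T_\ve)\,dy-\omega\;.
\]
Here $\omega$ vanishes as $N\to\infty$ and then $\ve\to0$, uniformly
over $\Theta\in\mc U$. By lower semicontinuity, the infimum of $S$ over
the closure of $\mc U$ tends to $S(F)$ as $\ve\to0$. It is therefore at
least $S(F_\ve)-\delta/2$ for small $\ve$. Theorem \ref{t-av}(a) now
yields \eqref{7-2}.
\end{proof}

\appendix

\section{A jump near a barrier}
\label{secA}

\begin{lemma}
\label{l-jump}
Assume that $\Pb[v=1]=0$, and fix $M\ge1$. For each sufficiently small
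$s>0$ there exists $c>0$ such that
\[
\E\Big[(1-vt)^{-s}\Big(1+\frac{wt}{1-t}\Big)^{-s}\Big]\;\le\;1-c\,t^2
\]
for all $t\in[0,1)$ with $(1-t)^{-s}\le M$.
\end{lemma}

\begin{proof}
Let
\[
X=-\log(1-vt)\;,\qquad X'=\log\Big(1+\frac{vt}{1-t}\Big)\;,\qquad
\tau=-\log(1-t)\;.
\]
Then $0\le X,X'\le\tau$. If $a\ge1\ge b$, then $ab-1\le(a-1)+(b-1)$.
Since $v$ and $w$ have the same law, it is enough to prove that
\[
Q\;:=\;\E[e^{sX}-1]-\E[1-e^{-sX'}]\;\le\;-c\,t^2\;.
\]

As $t\to1$, dominated convergence gives $\E[X]/\tau\to0$, because $v<1$
almost surely, and $\E[X']/\tau\to\Pb[v>0]>0$. Choose $t_0\in(0,1)$,
independent of $s$, such that $2M^2\,\E[X]\le\E[X']$ for $t\ge t_0$. For
these values of $t$, since $e^{s\tau}\le M$,
\[
Q\;\le\;sM\,\E[X]-\frac sM\,\E[X']\;\le\;-\frac s{2M}\,\E[X']\;,
\]
which is bounded above by a negative constant.

For $t\le t_0$ and $s\le1$, Taylor's formula gives
$Q\le-s\,\E[X'-X]+Cs^2t^2$, where $C$ depends only on $t_0$. Moreover,
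\[
X'-X=\log\Big(1+v(1-v)\,\frac{t^2}{1-t}\Big)\;\ge\;\frac12\,v(1-v)\,t^2\;.
\]
Since $\E[v(1-v)]>0$, the bound follows for small $s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} E. N. Barron, R. Jensen: Semicontinuous viscosity solutions
for Hamilton--Jacobi equations with convex Hamiltonians. Comm. Partial
Differential Equations {\bf 15} (1990).

\bibitem{BDGJL02} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio,
C. Landim: Macroscopic fluctuation theory for stationary non-equilibrium
states. J. Stat. Phys. {\bf 107}, 635--675 (2002).

\bibitem{BDGJL03} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio,
C. Landim: Large deviations for the boundary driven symmetric simple
exclusion process. Math. Phys. Anal. Geom. {\bf 6}, 231--267 (2003).

\bibitem{BDGJL15} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio,
C. Landim: Macroscopic fluctuation theory. Rev. Mod. Phys. {\bf 87}, 593
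(2015).

\bibitem{BGL} L. Bertini, D. Gabrielli, J. L. Lebowitz: Large deviations
for a stochastic model of heat flow. J. Stat. Phys. {\bf 121}, 843--885
(2005).

\bibitem{BG} T. Bodineau, G. Giacomin: From dynamic to static large
deviations in boundary driven exclusion particle systems. Stochastic
Process. Appl. {\bf 110}, 67--81 (2004).

\bibitem{BEL} A. Bouley, C. Erignoux, C. Landim: Steady state large
deviations for one-dimensional, symmetric exclusion processes in weak
contact with reservoirs. arXiv preprint (2021).

\bibitem{CFFGR} G. Carinci, C. Franceschini, R. Frassek, C. Giardin\`a,
F. Redig: Large deviations and additivity principle for the open
harmonic process. Comm. Math. Phys. {\bf 406}, 103 (2025).

\bibitem{CFGGT} G. Carinci, C. Franceschini, D. Gabrielli, C.
Giardin\`a, D. Tsagkarogiannis: Solvable stationary non equilibrium
states. J. Stat. Phys. {\bf 191} (2024).

\bibitem{CPM} S. Chatterjee, P. Pradhan, P. K. Mohanty: Gammalike mass
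distributions and mass fluctuations in conserved-mass transport
processes. Phys. Rev. Lett. {\bf 112}, 030601 (2014).

\bibitem{DKP} A. Das, A. Kundu, P. Pradhan: Einstein relation and
hydrodynamics of nonequilibrium mass transport processes. Phys. Rev. E
{\bf 95}, 062128 (2017).

\bibitem{DFG} A. De Masi, P. A. Ferrari, D. Gabrielli: Hidden
temperature in the KMP model. J. Stat. Phys. {\bf 191} (2024).

\bibitem{DZ} A. Dembo, O. Zeitouni: {\it Large Deviations Techniques and
Applications}, second edition. Springer, 1998.

\bibitem{DHS} B. Derrida, O. Hirschberg, T. Sadhu: Large deviations in
the symmetric simple exclusion process with slow boundaries. J. Stat.
Phys. {\bf 182}, 15 (2021).

\bibitem{DLS} B. Derrida, J. L. Lebowitz, E. R. Speer: Large deviation
of the density profile in the steady state of the open symmetric simple
exclusion process. J. Stat. Phys. {\bf 107}, 599--634 (2002).

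\bibitem{Ev} L. C. Evans: The perturbed test function method for
viscosity solutions of nonlinear PDE. Proc. Roy. Soc. Edinburgh Sect. A
{\bf 111}, 359--375 (1989).

\bibitem{FK} J. Feng, T. G. Kurtz: {\it Large Deviations for Stochastic
Processes}. American Mathematical Society, 2006.

\bibitem{FF} P. A. Ferrari, L. R. G. Fontes: Fluctuations of a surface
submitted to a random average process. Electron. J. Probab. {\bf 3},
1--34 (1998).

\bibitem{GI} D. Gabrielli, F. Iacovissi: Large deviations and the matrix
product ansatz. arXiv:2601.11820.

\bibitem{GRT} C. Giardin\`a, F. Redig, B. van Tol: Intertwining and
propagation of mixtures for generalized KMP models and harmonic models.
J. Stat. Phys. {\bf 192} (2025).

\bibitem{KMP} C. Kipnis, C. Marchioro, E. Presutti: Heat flow in an
exactly solvable model. J. Stat. Phys. {\bf 27}, 65--74 (1982).

\bibitem{KG} J. Krug, J. Garc\'ia: Asymmetric particle systems on
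$\bb R$. J. Stat. Phys. {\bf 99}, 31--55 (2000).

\bibitem{RM} R. Rajesh, S. N. Majumdar: Conserved mass models and
particle systems in one dimension. J. Stat. Phys. {\bf 99}, 943--965
(2000).

\bibitem{SS} S. Saha, T. Sadhu: Steady-state density large deviations in
driven diffusive systems. arXiv:2501.03164.

\bibitem{TKL} J. Tailleur, J. Kurchan, V. Lecomte: Mapping
out-of-equilibrium into equilibrium in one-dimensional transport models.
J. Phys. A {\bf 41}, 505001 (2008).

\end{thebibliography}

\end{document}
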